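# A linear hyperbolic group with no discrete faithful representation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a torsion-free word-hyperbolic subgroup of $\mathrm{GL}_n(\mathbb R)$ that has no discrete faithful representation over any local field. In particular, it has no quasi-isometrically embedded representation and no Anosov representation. The same group is not linear over $\overline{\mathbb Q}$ and does not embed in a compact Lie group. The main tool is a theorem that builds linear hyperbolic groups in all of whose representations the logarithms of certain elements satisfy prescribed linear relations.

## 1. Introduction

Representations are finite-dimensional, and "hyperbolic" means word-hyperbolic.

Tsouvalas [Ts] constructed finitely presented linear groups with no quasi-isometrically embedded representation over any local field; see also Llosa Isenrich–Tsouvalas [LT]. These groups are fiber products and are not hyperbolic. For hyperbolic groups, the only known obstruction to a discrete or Anosov representation has been non-linearity, discovered by M. Kapovich [MK] (see also [CST]). The best previous results on linear hyperbolic groups are as follows.

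- Cubulated hyperbolic groups are linear over $\mathbb Z$ [Ag, HW] and have Anosov representations [DFWZ].
- Tholozan and Tsouvalas [TT] found linear hyperbolic groups with no discrete faithful representation into a semisimple Lie group of *rank one*. They asked whether some linear hyperbolic group has no discrete faithful representation in any real linear group [TT, §1.4].
- Douba and Tsouvalas [DT] proved the linearity of further candidates. They record as open whether every linear hyperbolic group has an Anosov representation (see also [BPS, Remark 3.6]). They also note that they know no linear hyperbolic group that fails to embed in a compact Lie group.

We settle these questions.

**Theorem A.** *There is a torsion-free hyperbolic group $H<\mathrm{GL}_n(\mathbb R)$, for some $n$, with the following properties.*

1. *$H$ is not isomorphic to a discrete subgroup of $\mathrm{GL}_d(k)$, for any $d$ and any local field $k$, or of any Lie group with finitely many components. Hence no representation of $H$ over a local field is a quasi-isometric embedding, and $H$ has no Anosov representation.*
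2. *$H$ does not embed in a compact Lie group.*
3. *$H$ has no faithful representation over $\overline{\mathbb Q}$. In particular it is not linear over $\mathbb Z$ or over any number field.*

All three parts come from one general theorem. Let $A$ be a group and $X$ a nonempty free $A$-set with finitely many orbits. Let $F(X)$ be the free group on letters $x_p$, $p\in X$, and form $F(X)\rtimes A$ with $ax_pa^{-1}=x_{ap}$.

A *separating kernel* is a symmetric $A$-invariant function $\kappa:X\times X\to\mathbb C$ of finite rank such that $\kappa(p,p')=0$ if and only if $p=p'$. A *relation* of $\kappa$ is an element $r=\sum r(p)p\in\mathbb Z[X]$ with $\sum_p r(p)=0$ and $\sum_p r(p)\kappa(p,p')=0$ for all $p'$.

**Theorem B.** *Let $A$ be torsion-free hyperbolic, and let $R$ be a finite set of relations of a separating kernel on $X$. There is a torsion-free hyperbolic group $H$, linear over $\mathbb C$, which contains $F(X)\rtimes A$ and a cocompact lattice of $\mathrm{Sp}(2,1)$, and has the following property.*

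*For every $\rho:H\to\mathrm{GL}_d(\mathbb C)$ there are matrices $L_p\in M_d(\mathbb C)$, an integer $m\ge1$ and a polynomial $Q$ such that*
$$L_{ap}=\rho(a)L_p\rho(a)^{-1},\qquad \rho(x_p^m)=Q(L_p),\qquad \sum_p r(p)L_p=0$$
*for all $a\in A$, $p\in X$ and $r\in R$. If $\rho$ has algebraic entries, so do the $L_p$.*

The $L_p$ are normalized logarithms of the $\rho(x_p)$. A superrigid lattice forces a three-term relation between such logarithms. Four lattices glued in a cycle force a four-term relation, and a disc tiled by squares forces an arbitrary one. The main difficulty is to keep the group linear. This is possible because a cycle of four lattices is flexible: its two diagonals are free parameters, and we can make them transcendental.

The use of superrigid lattices as vertex groups follows [CST, TT]. Proving faithfulness by a leading coefficient in a transcendental parameter is a classical method [Sh], and Lemma 3 is a version for trees of the criterion in [DT, §2].

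We use the following known results.

- **Superrigidity.** Let $\Gamma<\mathrm{Sp}(2,1)$ be a cocompact lattice. Every complex representation of $\Gamma$ is the product of a continuous representation of $\mathrm{Sp}(2,1)$ and a commuting representation with bounded image ([Co]; see [FH, Theorem 3.7]). Every representation of $\Gamma$ over a non-archimedean local field has bounded image [GS].
- **Combination theorem** ([BF]; see [IK]). Consider a finite graph of hyperbolic groups with quasiconvex edge groups. If all sufficiently long segments of the Bass–Serre tree have trivial pointwise stabilizer, then the fundamental group is hyperbolic.
- **Linear Rips construction** [Ri, HW]. Every finitely presented group is the quotient of a torsion-free hyperbolic subgroup of some $\mathrm{GL}_n(\mathbb Z)$ by a finitely generated normal subgroup.
- **Auslander's theorem** [Ra, Theorem 8.24]. If a discrete subgroup of a connected Lie group is projected to the quotient by the solvable radical, then the closure of its image has solvable identity component.

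## 2. A lattice and a three-term relation

Put $K=\mathbb Q(\sqrt2)$, $O=\mathbb Z[\sqrt2]$ and $\alpha=2^{1/4}$. Consider a quadratic space with a vector $e$ such that $\langle e,e\rangle=-\sqrt2$, and a unit vector $v\perp e$. Let $h_v(z)$ be the isometry that multiplies $e\pm\alpha v$ by $z^{\pm1}$ and fixes $\{e,v\}^\perp$. Write $z^{\pm1}=c\pm\alpha s$, so that $c^2-\sqrt2s^2=1$. Then
$$
\begin{aligned}
(h_v(z)-1)w&=\langle v,w\rangle\big((c-1)v+se\big)\qquad(w\perp e),\\
(h_v(z)-1)e&=\sqrt2\,sv+(c-1)e .
\end{aligned}\tag{1}
$$
We have $h_{-v}(z)=h_v(z)^{-1}$. The derivative of $h_v(z)$ at $z=1$ is $Y_v/\alpha$, where $Y_vw=\langle v,w\rangle e-\langle e,w\rangle v$. Note that $Y_v$ is linear in $v$.

Let $\Lambda=Oe\oplus Ov_1\oplus Ov_2$ and $v_3=-v_1-v_2$, where the $v_i$ are unit vectors orthogonal to $e$ and $\langle v_i,v_j\rangle=-\frac12$ for $i\ne j$. This form has signature $(2,1)$. Its Galois conjugate is positive definite, so it is anisotropic over $K$.

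Let $D$ be the Hamilton quaternion algebra over $K$, and extend the form to a Hermitian form on $\Lambda\otimes_O O[\mathbf i,\mathbf j,\mathbf k]$. Fix a large multiple $q$ of $9$. Let $\Gamma$ be the group of isometries of this module that are congruent to $1$ modulo $q$. It is a torsion-free cocompact arithmetic lattice in $\mathrm{Sp}(2,1)$. Let $S<\Gamma$ be the subgroup of matrices with entries in $O$. Its elements have determinant $1$.

By (1),
$$h_{v_i}(z)\in S\iff c-1,\ s\in 2qO.\tag{2}$$
These $z$ form a discrete torsion-free subgroup of $\mathbb R^\times$, independent of $i$. It is infinite because the unit groups of $\mathbb Q(\alpha)$ and $K$ have ranks $2$ and $1$. Let $\lambda$ be its generator with $|\lambda|>1$. From now on write
$$h_v=h_v(\lambda),\qquad \gamma_i=h_{v_i}\in S .$$
Let $n_i\in\Lambda$ be a nonzero vector orthogonal to $e$ and $v_i$, chosen independently of $q$.

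**Lemma 1.** *For $q$ large enough, the following hold.*

(a) *The elements $\gamma_1,\gamma_2,\gamma_3$ freely generate a quasiconvex subgroup of $\Gamma$.*

(b) *If $g\in S$ and $\langle n_i,gn_j\rangle=\langle n_i,n_j\rangle$, then $g\in\langle\gamma_i\rangle\langle\gamma_j\rangle$.*

(c) *If $g\in\Gamma$ and $g\gamma_j^lg^{-1}=\gamma_i^k\ne1$, then $i=j$ and $g\in\langle\gamma_i\rangle$.*

*Proof.* (a) The $\gamma_i$ translate along three fixed, distinct, concurrent lines in a totally geodesic real hyperbolic plane. By discreteness, $|\lambda|\to\infty$ as $q\to\infty$. So for large $q$ they generate a Schottky group.

(b) The projections of $n_j$ and $gn_j$ to $n_i^\perp$ have the same norm. If $i=j$, anisotropy gives $gn_i=n_i$, so $g\in\langle\gamma_i\rangle$.

Suppose $i\neq j$. A $K$-rational rotation $h=h_{v_i}(z)$ of the plane $n_i^\perp$ takes the first projection to the second. Thus $g=hh'$, where $h'$ fixes $n_j$ and has determinant $1$. It suffices to show that the parameters $c,s$ of $h$ satisfy (2).

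We may take $n_j=2v_i+v_j$. Then
$$(g-1)n_j=\tfrac32\big((c-1)v_i+se\big)\in q\Lambda,$$
so $3(c-1)$ and $3s$ lie in $2qO$. In the basis $e,v_i,v_j$, the map $h'$ preserves the $v_i$-coordinate. Hence the $v_i$-coordinate of $g^{-1}e$ is $-\sqrt2s$, and it lies in $qO$. Together these give $s\in2qO$. Finally $(c-1)(c+1)=\sqrt2s^2\in2qO$, and $c+1\equiv2\pmod 3$ because $9\mid q$. Since also $3(c-1)\in2qO$, we get $c-1\in2qO$.

(c) Let $\Pi_i$ be the orthogonal projector onto the span of $e,v_i$. It projects onto the image of $\gamma_i^k-1$ along its kernel, so $g\Pi_jg^{-1}=\Pi_i$. The matrices $2\Pi_i$ and $2\Pi_j$ are integral, hence congruent modulo $q$. For large $q$ this forces $i=j$.

Then $g$ lies in the maximal cyclic subgroup of $\Gamma$ containing $\gamma_i$. Conjugating matrix entries by $\mathbf i$ or $\mathbf j$ defines automorphisms of $\Gamma$. They fix $\gamma_i$, so they fix this cyclic subgroup pointwise. Thus $g\in S$. Now $gn_i=\pm n_i$, and the congruence condition forces the plus sign. Apply (b). ∎

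Let $\lambda'$ be the conjugate of $\lambda\in\mathbb Q(\alpha)$ under $\alpha\mapsto\sqrt{-1}\,\alpha$. It has modulus $1$ and is not a root of unity. So $\lambda$ and $\lambda'$ are multiplicatively independent.

Call $g\in\mathrm{GL}_d(\mathbb C)$ *tame* if, for some $m\ge1$, the matrix $g^m$ is diagonalizable with eigenvalues of the form $\lambda^{ma}\lambda'^{mb}$, where $a,b\in\mathbb Z$. Let $L(g)$ act on the corresponding eigenspace by $a+b\sqrt{-1}$. This does not depend on $m$. The map $L$ commutes with conjugation, and $L(g^{-1})=-L(g)$. The matrix $g^m$ is a polynomial in $L(g)$. If $g$ has algebraic entries, so does $L(g)$.

**Lemma 2.** *For every $\rho:\Gamma\to\mathrm{GL}_d(\mathbb C)$, the matrices $\rho(\gamma_i)$ are tame and $\sum_{i=1}^3L(\rho(\gamma_i))=0$.*

*Proof.* The two embeddings of $K$ embed $\Gamma$ in $\mathrm{Sp}_6(\mathbb C)\times\mathrm{Sp}_6(\mathbb C)$. It is a standard consequence of superrigidity that $\rho$ agrees on a finite-index subgroup with a rational representation $\widehat\rho$ of this product.

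We recall the argument, by induction on $d$. The assertion is preserved by direct sums, tensor products, and twisting by $\mathrm{Aut}(\mathbb C)$. If some twist of $\rho$ is unbounded, superrigidity writes that twist as $\bigoplus\pi_i\otimes\rho_i$, with $\pi_i$ rational and $\dim\rho_i<d$. Induction applies. If all twists are bounded, then $\rho$ is semisimple with algebraic traces, so it is conjugate to a representation over a number field. That representation is bounded at every place, so it has finite image.

Thus, for suitable $m$, the matrix $\rho(\gamma_i^m)$ is the value at $(\lambda^m,\lambda'^m)$ of a rational representation of $(\mathbb C^\times)^2$. This representation is the composite of $\widehat\rho$ with the cocharacter $h_{v_i}(\cdot)$ and its Galois conjugate. So $\rho(\gamma_i)$ is tame. Differentiating gives
$$L(\rho(\gamma_i))=\alpha^{-1}\,d\widehat\rho\,(Y_{v_i},Y'_{v_i}),$$
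where $Y'_{v_i}$ is the Galois conjugate of $Y_{v_i}$. Now use $v_1+v_2+v_3=0$. ∎

## 3. Faithful representations of amalgams

### Trees of groups

Let $C\le G\le H$. Say that $C$ is *detected in $G$* if there are finitely many triples $(Z,\xi,\eta)$ with the following properties:

- $Z$ is a complex representation of $H$, and $\xi\in Z$ and $\eta\in Z^*$ are fixed by $C$;
- every $g\in G\setminus C$ satisfies $\eta(g\xi)\ne\eta(\xi)$ for at least one triple.

**Lemma 3.** *Let $H$ be the fundamental group of a finite tree of countable groups. Suppose that each edge group is detected in both adjacent vertex groups, and that some complex representation of $H$ is faithful on one vertex group. Then $H$ is linear over $\mathbb C$.*

*Proof.* Fix an edge $f$. Take the direct sum of its triples for both endpoints, scale the covectors generically, and subtract a constant using a trivial summand. This gives a single $G_f$-fixed pair $\xi_f^0,\eta_f^0$ such that, on both adjacent vertex groups, $\eta_f^0(g\xi_f^0)$ vanishes exactly on $G_f$.

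Let $\rho$ be the direct sum of these representations over all edges, the given representation, and a trivial representation. The last has a basis $(\epsilon_f)$ indexed by the edges and one extra symbol. Put
$$\xi_f=\xi_f^0+\epsilon_f,\qquad \eta_f=\eta_f^0+\sum_{f'\ne f}\epsilon_{f'}^*,\qquad z_f=1+w\,\xi_f\eta_f .$$
Here $w\in\mathbb C$ is transcendental over the countable field generated by the entries of $\rho(H)$ and of these vectors and covectors. Then $z_f$ commutes with $\rho(G_f)$, and $z_f^{-1}=1-w\,\xi_f\eta_f$. Also $\eta_f(\rho(g)\xi_{f'})=1$ for all $g\in H$ and all edges $f\neq f'$.

Root the tree at the given vertex. If $f_1,\dots,f_k$ is the path from the root to $v$, conjugate $\rho|_{G_v}$ by $z_{f_1}\cdots z_{f_k}$. This defines a new representation of $H$, faithful on the root group.

Any element outside the root group is given by a reduced loop $g_0f_1g_1\cdots f_mg_m$ with $m\ge1$, where $g_i\notin G_{f_i}$ whenever $f_i=f_{i+1}$. Its image is $\rho(g_0)z_{f_1}^{\pm1}\rho(g_1)\cdots z_{f_m}^{\pm1}\rho(g_m)$. The coefficient of $w^m$ is
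$$\pm\prod_{i=1}^{m-1}\eta_{f_i}\big(\rho(g_i)\xi_{f_{i+1}}\big)\cdot\rho(g_0)\,\xi_{f_1}\eta_{f_m}\,\rho(g_m)\ne0 .$$
So the image is not the identity. ∎

### Bending

Let $V$ be a nondegenerate quadratic space. For $\varphi,\psi\in V^*$ and $g\in\mathrm O(V)$, put
$$[\varphi,g,\psi]=\varphi\big((g-1)\psi^\sharp\big),$$
where $\psi^\sharp\in V$ is dual to $\psi$. For $G\le \mathrm O(V)$, write $G_\varphi$ for the stabilizer of $\varphi$. The bracket is constant on each double coset $G_\varphi gG_\psi$.

Call $\Phi\subset V^*$ *sharp for $G$* if, for all $\varphi,\psi\in\Phi$ and $g\in G$,
$$[\varphi,g,\psi]=0\ \Longrightarrow\ g\in G_\varphi G_\psi .$$
By Lemma 1(b), the set of all multiples of the three functionals $\langle n_i,\cdot\rangle$, including zero, is sharp for $S$. The stabilizer of $\langle n_i,\cdot\rangle$ is $\langle\gamma_i\rangle$.

For a nondegenerate subspace $V'\subset V$, we regard $\mathrm O(V')$ as a subgroup of $\mathrm O(V)$. On this subgroup, brackets and stabilizers depend only on the restrictions of the functionals to $V'$.

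**Lemma 4.** *Let $V=V_1+V_2$ be a vector space over a field $k$ of characteristic zero, with $V_0=V_1\cap V_2$ of codimension one in each $V_i$. Let $\beta_0$ be a symmetric form on $V$ that is nondegenerate on $V_0$, $V_1$ and $V_2$. Let $\nu_1,\nu_2\in V^*$ have kernels $V_2,V_1$ respectively. For an indeterminate $\sigma$, give $V\otimes k(\sigma)$ the nondegenerate form*
$$\beta_0+\sigma(\nu_1\otimes\nu_2+\nu_2\otimes\nu_1).$$
*Let $G_i\le\mathrm O(V_i)$ satisfy $(G_1)_{\nu_1}=(G_2)_{\nu_2}=:C$ in $\mathrm O(V_0)$. Let $\Phi\subset V^*$ contain $\nu_1,\nu_2$, and suppose $\Phi|_{V_i}$ is sharp for $G_i$.*

*Then $G=\langle G_1,G_2\rangle$ is the amalgam $G_1*_CG_2$, the set $\Phi$ is sharp for $G$, and*
$$G_\varphi=\langle (G_1)_\varphi,(G_2)_\varphi\rangle\qquad(\varphi\in\Phi).$$

*Proof.* Let $g\in G_i$. The vector $(g-1)\psi^\sharp$ does not depend on $\sigma$. The operator $g-1$ is affine in $\sigma$, and its $\sigma$-coefficient is
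$$w\mapsto\nu_{3-i}(w)\,(g-1)(\nu_i|_{V_i})^\sharp .$$
Now let $g=g_1\cdots g_m$ with $m\ge2$, where the factors lie alternately in $G_1\setminus C$ and $G_2\setminus C$. Write $\mu_j=\nu_i$ when $g_j\in G_i$. Expand $g-1$ as a sum of products of the operators $g_j-1$. This shows that $[\varphi,g,\psi]$ is a polynomial in $\sigma$, in which the coefficient of $\sigma^{m-1}$ is
$$[\varphi,g_1,\mu_1]\cdot\prod_{j=2}^{m-1}[\mu_j,g_j,\mu_j]\cdot[\mu_m,g_m,\psi].\tag{3}$$
The middle factors are nonzero by sharpness. Taking $\varphi=\mu_1$ and $\psi=\mu_m$ shows that $g\ne1$. So $G=G_1*_CG_2$.

Put $E_\varphi=\langle (G_1)_\varphi,(G_2)_\varphi\rangle$. Suppose $[\varphi,g,\psi]=0$ with $\varphi,\psi\in\Phi$. Replace $g$ by an element of $E_\varphi gE_\psi$ of least syllable length $m$. If $m\ge2$, minimality and sharpness make the first and last factors of (3) nonzero too, a contradiction. So $g$ lies in some $G_i$, and sharpness there gives $g\in E_\varphi E_\psi$. This proves that $\Phi$ is sharp for $G$. Taking $\psi=\varphi$ and $g\in G_\varphi$ gives $G_\varphi=E_\varphi$. ∎

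### A cycle of four surface groups

Let $\sigma_1,\sigma_2\in\mathbb C$ be algebraically independent over $K$. Let $V_T$ have basis $e,f_0,\dots,f_3$, with indices modulo $4$. The $f_j$ are unit vectors orthogonal to $e$, and
$$\langle f_{j-1},f_j\rangle=\tfrac12,\qquad\langle f_0,f_2\rangle=\sigma_1,\qquad\langle f_1,f_3\rangle=\sigma_2 .$$
Both $V_T$ and the span of the differences $f_j-f_{j-1}$ are nondegenerate, since their Gram determinants are nonzero at $\sigma_1=\sigma_2=\frac12$. The isometric embeddings
$$(e,v_1,v_2,v_3)\mapsto(e,\ f_{j-1},\ f_j-f_{j-1},\ -f_j)\tag{4}$$
give four copies $S_j\le \mathrm O(V_T)$ of $S$. Put
$$T=\langle S_1,\dots,S_4\rangle,\qquad E=\langle h_{f_j-f_{j-1}}:j\in\mathbb Z/4\rangle .$$
Let $\eta_j$ be the $f_j$-coordinate, and let $\eta_*=\sum_j\eta_j$.

**Lemma 5.** *The group $T$ is obtained from $S_1*S_2*S_3*S_4$ by identifying, for each $j$, the copies of $h_{f_j}$ in $S_j$ and $S_{j+1}$. The set $\Phi=\{\eta_0,\dots,\eta_3,\eta_*\}$ is sharp for $T$, and*
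$$T_{\eta_*}=E,\qquad T_{\eta_{j+1}}\cap T_{\eta_{j+2}}=S_j .$$

*Proof.* Under (4), each element of $\Phi$ restricts to a multiple of some $\langle n_i,\cdot\rangle$. So $\Phi$ restricts to a sharp set for each $S_j$. Lemma 4, with $k=K$ and $\sigma=\sigma_1$, gives
$$T':=\langle S_1,S_2\rangle=S_1*_{\langle h_{f_1}\rangle}S_2,\qquad T'':=\langle S_3,S_4\rangle=S_3*_{\langle h_{f_3}\rangle}S_4 .$$
These groups act on the spans of $e,f_0,f_1,f_2$ and of $e,f_2,f_3,f_0$, and $\Phi$ restricts to a sharp set for each. The stabilizer formula gives
$$T'_{\eta_1}=\langle h_{f_0},h_{f_2}\rangle=T''_{\eta_3}.$$
Apply Lemma 4 again, with $k=K(\sigma_1)$ and $\sigma=\sigma_2$. Then $T$ is the amalgam of $T'$ and $T''$ over this subgroup, which is the asserted presentation, and $\Phi$ is sharp for $T$.

The stabilizer formula also gives $T_{\eta_*}=E$, $T_{\eta_3}=T'$ and $T_{\eta_1}=T''$. Likewise it gives $T'_{\eta_2}=S_1$, $T'_{\eta_0}=S_2$, $T''_{\eta_0}=S_3$ and $T''_{\eta_2}=S_4$. ∎

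## 4. Cutting relations into squares

Fix $A,X,\kappa,R$ as in Theorem B. Extend $\kappa$ bilinearly to $\mathbb C[X]$, let $\varepsilon$ be the sum of coefficients, and put
$$U_0=\mathbb C[X]/(\ker\varepsilon\cap\operatorname{rad}\kappa).$$
This is a finite-dimensional $A$-module in which $R$ vanishes, and $\varepsilon$ and $\kappa$ descend to it. Distinct points of $X$ give non-proportional nonzero vectors. In particular $A$ acts faithfully on $U_0$. Fix $p_0\in X$.

We may assume $R\neq\emptyset$, by adding the zero relation. Write each $r\in R$ as $r_1+\dots+r_\ell$ with $r_i\in\pm X$. The length $\ell$ is even. By inserting pairs $p-p$, arrange that $\ell\ge4$ and that every orbit of $X$ occurs.

For each $r$, take a disc with *outer* vertices $o_i$ and *inner* vertices $c_i$ and $c_*$, where $i\in\mathbb Z/\ell$. It is tiled by the oriented squares
$$(o_{i-1},o_i,c_i,c_{i-1})\qquad\text{and}\qquad(c_{2i},c_{2i+1},c_{2i+2},c_*).$$
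The disjoint union of these discs has a simple bipartite 1-skeleton. Each inner vertex has at most one outer neighbour. Let $I$ be the set of inner vertices. Let $\mathcal E$ be the set of edges with an inner endpoint, each given an orientation. An edge in $\mathcal E$ is determined by its set of inner endpoints.

Put $U=U_0\oplus\bigoplus_{c\in I}U_c$, where each $U_c$ is a copy of $U_0$. Place $o_i$ at $r_1+\dots+r_i\in U_0$, and place $c\in I$ at the copy of $p_0$ in $U_c$. Each oriented edge now determines a vector. So each element of the free $A$-set
$$P=X\sqcup(A\times\mathcal E)$$
determines a nonzero vector of $U$, equivariantly. We denote this vector by the same letter.

Label the edge from $o_{i-1}$ to $o_i$ by $r_i$. The boundary of each square $\square$ then reads $w_1,\dots,w_4\in\pm P$, with $\sum w_j=0$ in $U$. The four underlying elements of $P$ are distinct, and we call them the *sides* of $\square$. Let $W_\square\subset U$ be their span.

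Let $\mathcal B$ be the affine space of $A$-invariant symmetric bilinear forms $\beta$ on $U$ with $\beta(p,p)=1$ for all $p\in P$.

**Lemma 6.**

(a) *The only elements of $P$ lying in $W_\square$ are the sides of $\square$.*

(b) *The space $\mathcal B$ is nonempty. For distinct $p,p'\in P$, the affine function $\beta\mapsto\beta(p,p')$ is not constant on $\mathcal B$.*

(c) *For each square, the map $\mathcal B\to\mathbb C^2$ giving the squared lengths of its two diagonals is onto.*

*Proof.* (a) The $U_c$-component of a vector in $W_\square$ is a multiple of $p_0$, and is zero unless $c$ is a vertex of $\square$. So if $(a,\omega)\in A\times\mathcal E$ lies in $W_\square$, then $a=1$ and the inner endpoints of $\omega$ are vertices of $\square$.

For a square meeting the boundary of its disc, this makes $\omega$ a side. For a square containing $c_*$, the inner components of any vector in $W_\square$ sum to zero. So both endpoints of $\omega$ are inner, and again $\omega$ is a side. Finally, $W_\square\cap U_0$ is $\mathbb Cr_i$ in the first case and $0$ in the second. This deals with elements of $X$.

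(b) Write $\varepsilon_0,\kappa_0$ and $\varepsilon_c,\kappa_c$ for $\varepsilon,\kappa$ on the summands of $U$. For a symmetric matrix $(b_{cc'})$, consider the form $\sum b_{cc'}\,\varepsilon_c\otimes\varepsilon_{c'}$. It vanishes on $U_0$. It gives squared length $b_{cc}$ to an edge from $c$ to an outer vertex, and $b_{cc}+b_{c'c'}-2b_{cc'}$ to an edge $cc'$. Hence any invariant symmetric form on $U_0$ extends to one on $U$ with arbitrarily prescribed squared lengths on $\mathcal E$. Applying this to $\varepsilon_0\otimes\varepsilon_0$ shows that $\mathcal B\ne\emptyset$.

Call an invariant symmetric form $\delta$ a *direction* if $\delta(p,p)=0$ for all $p\in P$. We need a direction with $\delta(p,p')\neq0$. If $p,p'\in X$, extend $\kappa_0$ as above. If $p,p'$ are distinct translates of one edge in $\mathcal E$, use $\kappa_c$ for an inner endpoint $c$ of that edge.

For the other cases, let $c\in I$, and let $N(c)$ consist of $c$ and its neighbours. Let $\mu$ be a linear combination of $\varepsilon_0$ and the $\varepsilon_{c'}$ that is constant on $N(c)$. Then
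$$\delta_{c,\mu}=\varepsilon_c\otimes\mu+\mu\otimes\varepsilon_c$$
is a direction. The values of $\mu$ at inner vertices can be chosen freely, and $N(c)$ has at most one outer vertex. So there is such a $\mu$ that restricts to $\varepsilon_0$ on $U_0$. We claim:

$(*)$ *If $uu'$ is an edge not contained in $N(c)$, then $\mu$ can be chosen with $\mu(u)\ne\mu(u')$.*

If one endpoint, say $u$, is an inner vertex outside $N(c)$, take $\mu=\varepsilon_u$. Otherwise take $\mu|_{U_0}=\varepsilon_0$. This separates consecutive outer vertices, because $\varepsilon(r_i)=\pm1$. The remaining case is $u=o_i\notin N(c)$ and $u'=c_i\in N(c)$. If $c=c_{i\pm1}$, then $\mu(c_i)=\mu(o_{i\pm1})\ne\mu(o_i)$. If $c=c_*$, the constant value on $N(c)$ is arbitrary. This proves $(*)$.

Suppose $p$ is a translate of $\omega\in\mathcal E$ and $p'\in X$. Take $c$ to be an inner endpoint of $\omega$, and take $\mu|_{U_0}=\varepsilon_0$. Then $\delta_{c,\mu}(p,p')=\pm1$.

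Suppose $p,p'$ are translates of distinct edges $\omega,\omega'\in\mathcal E$. After swapping them if necessary, $\omega$ has an inner endpoint $c$ not on $\omega'$. There are no triangles, so $\omega'$ is not contained in $N(c)$. By $(*)$ we can make $\delta_{c,\mu}(p,p')=\pm\mu(\omega')$ nonzero.

(c) Each diagonal joins an inner vertex $c$ to a vertex $u\notin N(c)$. Apply $(*)$ to a side of the square at $u$. This gives $\mu(u)\ne\mu(c)$. The direction $\delta_{c,\mu}$ changes the squared length of this diagonal and not that of the other. ∎

## 5. Proof of Theorem B

### The group

Let $B=F(P)\rtimes A$, and put $x_{-p}=x_p^{-1}$. For each square $\square$, with boundary $w_1,\dots,w_4$, take four new letters $y_{\square,j}$ and four copies $\Gamma_{\square,j}$ of $\Gamma$, where $j\in\mathbb Z/4$. Let $B^+$ be the free product of $B$ with the free group on the new letters.

Define $H$ as the free product of $B^+$ and all the $\Gamma_{\square,j}$, modulo the relations
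$$(\gamma_1,\gamma_2,\gamma_3)=(y_{\square,j-1},\ x_{w_j},\ y_{\square,j}^{-1})\qquad\text{for the }\gamma_i\text{ in }\Gamma_{\square,j}.\tag{5}$$

Write $B^+=F(P^+)\rtimes A$, where $P^+$ consists of $P$ and the $A$-translates of the new letters. This is the free product of $A$ and a finitely generated free group. Let $\Delta_{\square,j}\subset P^+$ be the three letters occurring in (5). They lie in distinct orbits, so they generate a free factor of $B^+$.

By Lemma 1(a), $H$ is the fundamental group of a star of hyperbolic groups with quasiconvex edge groups. Its centre is $B^+$ and its leaves are the $\Gamma_{\square,j}$. In particular $H$ is torsion-free and contains $F(X)\rtimes A$ and $\Gamma$.

### Hyperbolicity

For distinct triples $(a,\square,j)$, the sets $a\Delta_{\square,j}$ share at most one letter. The edges of the Bass–Serre tree at the vertex fixed by $B^+$ correspond to the cosets $nF(a\Delta_{\square,j})$, with $n\in F(P^+)$ and $a\in A$. The stabilizer of such an edge is $nF(a\Delta_{\square,j})n^{-1}$.

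These cosets span subtrees of the Cayley tree of $F(P^+)$. Two distinct such subtrees are either disjoint or have at most one edge label in common. A nontrivial element fixing two of the Bass–Serre edges has its axis in both subtrees. So, within each of the two edge groups, it is conjugate to a power of one of the three distinguished generators.

Suppose $g\neq1$ fixes a segment of length five. This segment contains one of length four centred at a vertex of lattice type. After conjugating, the two middle edges are the cosets $F_3$ and $hF_3$ in a copy of $\Gamma$, where $F_3=\langle\gamma_1,\gamma_2,\gamma_3\rangle$ and $h\notin F_3$. The previous paragraph applies at both neighbouring vertices and gives
$$g=f\gamma_i^kf^{-1}=hf'\gamma_j^lf'^{-1}h^{-1}\qquad\text{with }f,f'\in F_3 .$$
Lemma 1(c) then gives $h\in F_3$, a contradiction. By the combination theorem, $H$ is hyperbolic.

### The relations hold in every representation

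Let $\rho:H\to\mathrm{GL}_d(\mathbb C)$. Every $x_p$ is conjugate to some $\gamma_2^{\pm1}$, so $\rho(x_p)$ is tame. Put $L_w=L(\rho(x_w))$ for $w\in\pm P$. Lemma 2 and (5) give
$$L_{w_j}=L(\rho(y_{\square,j}))-L(\rho(y_{\square,j-1})).$$
So $\sum_jL_{w_j}=0$ for every square. When we sum over the squares in the disc of $r$, the interior edges cancel. This leaves $\sum_p r(p)L_p=0$.

There are only finitely many conjugacy classes among the $\rho(x_p)$. So one exponent $m$ works for all $p$, and so does one polynomial $Q$, obtained by interpolating $a+b\sqrt{-1}\mapsto\lambda^{ma}\lambda'^{mb}$ at finitely many points. Equivariance and algebraicity are properties of $L$.

### Linearity

For $\beta\in\mathcal B$, form the nondegenerate quadratic space
$$V=\mathbb Ce\ \perp\ (U\oplus U^*)\ \perp\ \bigoplus_\square\mathbb C\ell_\square .$$
Here $U$ carries $\beta$, the subspace $U^*$ is totally isotropic and pairs naturally with $U$, and the $\ell_\square$ are orthonormal. Let $A$ act naturally on $U\oplus U^*$ and trivially on the other summands. Together with $x_p\mapsto h_p$, this defines $\pi_\beta:B\to\mathrm O(V)$.

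**Lemma 7.** *Let $n=x_{p_1}^{m_1}\cdots x_{p_k}^{m_k}$, where $k\geq1$, $m_i\neq0$ and $p_i\ne p_{i+1}$. Let $\varphi\in U^*$ satisfy $\varphi(p_1)\varphi(p_k)\ne0$. Then $\langle\varphi,\pi_\beta(n)\varphi\rangle$ is a nonzero polynomial function of $\beta\in\mathcal B$.*

*Proof.* Put $c_i=(\lambda^{m_i}+\lambda^{-m_i})/2$, which is not $1$. Expand $\pi_\beta(n)$ in the operators $h_{p_i}^{m_i}-1$, using (1) and $\langle\varphi,\varphi\rangle=0$. The result is
$$\varphi(p_1)\varphi(p_k)\prod_{i=1}^k(c_i-1)\prod_{i=1}^{k-1}\beta(p_i,p_{i+1})$$
plus terms of degree at most $k-2$. The displayed term has degree exactly $k-1$, by Lemma 6(b). ∎

Choose $\varphi_0\in U^*$ that is nonzero on every element of the countable set $P$. By Lemma 6(a), choose $\varphi_\square\in U^*$ that vanishes on the sides of $\square$ and on no other element of $P$.

By Lemmas 7 and 6(c), we can avoid countably many proper algebraic subsets of $\mathcal B$ and fix $\beta$ with two properties:

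- all the polynomials of Lemma 7 for $\varphi_0$ and the $\varphi_\square$ are nonzero at $\beta$;
- for each square, the squared lengths $d_1$ of $w_1+w_2$ and $d_2$ of $w_2+w_3$ are algebraically independent over $K$.

The choice of $\varphi_0$ shows that $\pi_\beta$ is faithful on $F(P)$.

For each square, form $V_T$ with $\sigma_i=1-d_i/2$. The assignments $e\mapsto e$ and $f_j-f_{j-1}\mapsto w_j$ preserve inner products, because the sides and diagonals have matching squared lengths. Send the orthogonal complement of their domain isometrically onto $\mathbb C\ell_\square$. This embeds $V_T$ in $V$ and gives subgroups $S_{\square,j}\le T_\square\le\mathrm O(V)$. The group $E_\square\le B$ generated by the four side letters maps isomorphically onto the subgroup $E$ of $T_\square$.

The embeddings (4) also let $\Gamma_{\square,j}$ act on $V\otimes_KD$, trivially on the orthogonal complement of the image of (4). The relations (5) hold, so we obtain
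$$\pi:H\to(\operatorname{End}(V)\otimes_KD)^\times .$$
There is also a retraction $H\to A$ that kills all letters and all lattices. It makes $U_0$ a representation of $H$, and $\pi\oplus U_0$ is faithful on $B$.

By the presentation in Lemma 5, $H$ is the fundamental group of a second tree of groups, with edges
$$B\ \overset{E_\square}{\text{———}}\ T_\square\ \overset{S_{\square,j}}{\text{———}}\ \Gamma_{\square,j}.$$
We check the detection hypothesis of Lemma 3 for this tree. On $B$ and $T_\square$, the representation $V\otimes_KD$ is a sum of four copies of $V$. So for these vertex groups we may use vectors and covectors of $V$.

*$E_\square$ is detected in $B$.* The matrix entries of $U_0$ detect the elements outside $F(P)$. The vector $\varphi_\square$ is isotropic and fixed by $E_\square$. If $n\in F(P)\setminus E_\square$, delete all side letters from both ends of $n$. This does not change $\langle\varphi_\square,\pi_\beta(n)\varphi_\square\rangle$, which is then nonzero by the choice of $\beta$.

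*$E_\square$ and $S_{\square,j}$ are detected in $T_\square$.* Use the vectors $\psi^\sharp\in V_T\subset V$ and the covectors $\langle\psi^\sharp,\cdot\rangle$. Take $\psi=\eta_*$ for $E_\square$, and $\psi=\eta_{j+1},\eta_{j+2}$ for $S_{\square,j}$. Detection follows from Lemma 5.

*$S_{\square,j}$ is detected in $\Gamma_{\square,j}$.* Let $H$ act on $\operatorname{End}(V)\otimes_KD$ by conjugation. Take $\xi=1\otimes\mathbf i$ and $\eta(b)=\operatorname{Tr}(b\xi^{-1})$, with the trace taken on $V\otimes_KD$. Both are fixed by $S_{\square,j}$. For $g\in\Gamma_{\square,j}\cong\Gamma$, the difference $\eta(g\cdot\xi)-\eta(\xi)$ is the $K$-linear trace of
$$g\,\mathbf i\,g^{-1}\mathbf i^{-1}-1$$
on $\Lambda\otimes_OD$. After Galois conjugation, this commutator preserves a positive definite form. So the trace vanishes only if $g$ commutes with $\mathbf i$. Use $\mathbf j$ in the same way. An element of $\Gamma$ that commutes with both lies in $S$.

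By Lemma 3, $H$ is linear over $\mathbb C$. This proves Theorem B. ∎

## 6. No discrete embedding and no compact embedding

Let $A=\mathbb Z$ act on $X=\mathbb Z$ by translation. Identify $\mathbb Z[X]$ with $\mathbb Z[u^{\pm1}]$.

**The group $H_1$.** Let $\zeta=(1+\sqrt{-15})/4$, a root of $2u^2-u+2$. It has modulus $1$. It is not an algebraic integer, so it is not a root of unity. Therefore
$$\kappa(j,k)=2-\zeta^{j-k}-\zeta^{k-j}$$
is a separating kernel, and $(u-1)(2u^2-u+2)$ is a relation. Let $H_1$ be given by Theorem B.

In any complex representation $\rho$ of $H_1$, the sequence $(L_k)$ satisfies a linear recurrence with the simple characteristic roots $1,\zeta,\zeta^{-1}$. So it is bounded, and hence so is $\rho(x_k^m)=Q(L_k)$. The elements $x_k^m$ are distinct. Thus $\rho$ is not discrete and faithful. This also covers real representations. Over a non-archimedean local field, the infinite subgroup $\Gamma$ has bounded image, with the same conclusion.

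Suppose that $H_1$ is discrete in a Lie group $\mathcal G$ with finitely many components, and put $H'=H_1\cap\mathcal G^\circ$. This is a non-elementary torsion-free hyperbolic group, so it has no nontrivial solvable normal subgroup. It therefore injects into the semisimple quotient $\overline{\mathcal G}$ of $\mathcal G^\circ$ by its radical. By Auslander's theorem, the identity component of its closure there is solvable. The group $H'$ meets this component in a dense subgroup that is normal in $H'$, so the component is trivial. Thus $H'$ is discrete in $\overline{\mathcal G}$.

Let $Z$ be the discrete centre of $\overline{\mathcal G}$, and let $\mathcal M$ be the closure of $H'Z$. Commutators in $\mathcal M$ lie in the discrete group $H'$, so $\mathcal M^\circ$ centralizes $H'$. Since $H'$ has trivial centre, the dense subgroup $\mathcal M^\circ\cap H'Z$ of $\mathcal M^\circ$ lies in $Z$. Hence $\mathcal M^\circ=1$. So the adjoint representation of $\overline{\mathcal G}$ is discrete and faithful on $H'$. Inducing it to $H_1$ gives a discrete faithful real representation, a contradiction.

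**The group $H_2$.** Apply Theorem B to $\kappa(j,k)=(j-k)^2$ and the relation $(u-1)^3$. In every complex representation $\rho$ of the resulting group $H_2$, the matrix $L_k$ is a polynomial function of $k$. So is $\rho(x_k^m)$. If $\rho$ is bounded, this polynomial is constant, and $\rho$ is not faithful. Thus $H_2$ embeds in no compact Lie group.

## 7. No faithful representation over the algebraic numbers

Fix a transcendental $t\in\mathbb C$. Put $\tau=t(t-1)$ and $\mathcal R=\mathbb Q[t,\tau^{-1}]$. This ring is a finitely generated module over $\mathbb Q[\tau^{2},\tau^{-2}]$.

We first build a hyperbolic group with a faithful representation over $\mathcal R$ that is unfaithful modulo every nonzero ideal. We then encode this representation by finitely many linear relations.

### Two matrix coefficients

Let $F$ be a free group of rank three. The next lemma uses the classical Diophantine description of the nonzero integers as the divisors of numbers $(2k-1)(3k-1)$.

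**Lemma 8.** *There is a representation $\theta_2$ of $F$ over $\mathbb Q[t^{\pm1}]$ with a matrix coefficient $f_2(g)=\eta_2(\theta_2(g)\xi_2)$ such that:*

- *$f_2(g)=f_2(g^{-1})$ and $f_2(g)|_{t=1}\ne0$ for all $g$;*
- *every nonzero ideal of $\mathcal R$ contains some $f_2(g)$.*

*Proof.* Map $F$ onto $\mathbb Z\times(\mathbb Z\wr\mathbb Z)$, realized as the group of pairs
$$\begin{pmatrix}1&k\\0&1\end{pmatrix},\quad\begin{pmatrix}t^l&b\\0&1\end{pmatrix}\qquad(k,l\in\mathbb Z,\ b\in\mathbb Z[t^{\pm1}]).$$
Put $f=(2k-1)(3k-1)+(t-1)b$ and $f_2(g)=f(g)f(g^{-1})$. Matrix coefficients are closed under sums, products and $g\mapsto g^{-1}$, so $f_2$ is one. The first property is clear.

Since $t-1$ is a unit, a nonzero ideal contains some $h\in\mathbb Z[t]$ with $h(1)\ne0$. By the Chinese remainder theorem, $(2k-1)(3k-1)=Nh(1)$ for some integers $k$ and $N$. Then $Nh$ is a value of $f$. ∎

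By the linear Rips construction, choose a torsion-free hyperbolic group $G<\mathrm{GL}_n(\mathbb Z)$ and a surjection $G\to F\times\mathbb Z$ with finitely generated kernel. Pull $\theta_2$ and $f_2$ back to $G$, and let $\chi:G\to\mathbb Z$ be the second coordinate. Choose $c\in G$ with trivial image in $F$ and with $\chi(c)=1$. Then $C=\langle c\rangle$ is maximal cyclic, hence malnormal.

For $g\in G$ put $c'=gcg^{-1}$, and define
$$f_1(g)=\sum_w\operatorname{tr}\big((c'-c)\,w(c,c')\big)^2 .$$
Here $w$ runs over the positive words of length at most $n^2$, including the empty word. The function $f_1$ is invariant under $C$ on both sides and vanishes on $C$.

Conversely, suppose $f_1(g)=0$. The words $w$ span the algebra generated by $c$ and $c'$. So every element of the ideal generated by $c'-c$ has trace zero, and this ideal is nilpotent. Then $\langle c,c'\rangle$ is solvable, hence cyclic, and $g\in C$. Thus $f_1$ vanishes exactly on $C$.

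Since $f_1$ is a regular function on $\mathrm{GL}_n$, its right translates span a finite-dimensional representation $\theta_1$ of $G$ over $\mathbb Q$. We have $f_1(g)=\eta_1(\theta_1(g)\xi_1)$, where $\xi_1=f_1$ and $\eta_1$ is evaluation at the identity. Both $\xi_1$ and $\eta_1$ are fixed by $C$.

### A representation with no faithful reduction

Put
$$\theta_0=\theta_1\otimes\theta_2,\qquad\theta=\tau^\chi\theta_0,\qquad\xi=\xi_1\otimes\xi_2,\qquad\eta=\eta_1\otimes\eta_2,\qquad z=1+\frac{\xi\eta}{t-1}.$$
Then $\eta(\theta_0(g)\xi)=f_1(g)f_2(g)$. In particular $\eta(\xi)=0$. Also $z$ commutes with $\theta(c)$.

Let $A=G*_CG*_CG$. It is torsion-free, and hyperbolic by the combination theorem. Write $g_{(j)}$ for the copy of $g\in G$ in the $j$-th factor. Define a representation $\Theta$ of $A$ over $\mathcal R$ by
$$\Theta(g_{(j)})=z^j\theta(g)z^{-j}\qquad(j=1,2,3).$$

**Lemma 9.** *The representation $\Theta$ is faithful. Its reduction modulo any nonzero ideal $J\subset\mathcal R$ is not faithful.*

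*Proof.* It is faithful on $C$, because $\theta(c)$ is $\tau$ times a rational matrix. The image of an element outside $C$ is a scalar multiple of
$$z^{j_1}\theta_0(g_1)z^{j_2-j_1}\cdots\theta_0(g_k)z^{-j_k},$$
where $g_i\notin C$ and all $k+1$ exponents of $z$ are nonzero. Multiply this matrix by $(t-1)^{k+1}$ and set $t=1$. Since $f_1(g_i)f_2(g_i)|_{t=1}\neq0$, the result is a nonzero multiple of $\xi\eta|_{t=1}$, which is a nonzero nilpotent matrix. So the image is not scalar.

Now choose $g\in G$ with $f_2(g)\in J$. We may assume $g\notin C$: otherwise replace $g$ by a conjugate of $c$ outside $C$, which does not change $f_2(g)$. Put $z'=\theta(g)z\theta(g)^{-1}$. As $f_2(g^{\pm1})\in J$, both $(z-1)(z'-1)$ and $(z'-1)(z-1)$ vanish modulo $J$. So $z$ and $z'$ commute modulo $J$. The reduced word $a=g_{(3)}g_{(2)}^{-1}g_{(1)}g_{(2)}^{-1}$ is nontrivial, and
$$\Theta(a)=z^3z'^{-1}z^{-1}z'z^{-2}\equiv1\pmod J .\qquad∎$$

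Let $\Psi=\Theta\otimes\Theta$, of dimension $N$. Then
$$\Psi(a)+\Psi(a)^{-1}\ne2\qquad(a\ne1).\tag{6}$$
Indeed, equality means $(\Psi(a)-1)^2=0$. Then one of $\pm\Theta(a)$ is unipotent. The tensor square of a nontrivial unipotent has a Jordan block of size at least three. So $\Theta(a)=\pm1$, and therefore $a=1$.

Let $M=M_N(\mathcal R)\oplus M_N(\mathcal R)$, with the action $a(Y,Y')=(\Psi(a)Y,\ Y'\Psi(a)^{-1})$.

**Lemma 10.** *The $\mathbb Q[A]$-module $M$ is finitely presented. Every submodule of finite codimension over $\mathbb Q$ contains $JM$ for some nonzero ideal $J\subset\mathcal R$.*

*Proof.* Over each copy of $G$, the module $M$ is a finite sum of copies of $\theta\otimes\theta$ and its dual. Each summand has the form $Z_1\otimes_{\mathbb Q}Z_2$, with $Z_1$ finite-dimensional over $\mathbb Q$. The factor $Z_2$ is a free $\mathcal R$-module of finite rank on which $G$ acts through $F\times\mathbb Z$, with $c$ acting by $\tau^{2}$ or $\tau^{-2}$.

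Thus $Z_2$ is free of finite rank over $\mathbb Q[C]$. Recording the action of the generators of $F$ on a basis gives a finite presentation over $\mathbb Q[F\times\mathbb Z]$. The kernel of $G\to F\times\mathbb Z$ is finitely generated, so $Z_2$ is finitely presented over $\mathbb Q[G]$. Tensoring with $Z_1$ is exact and preserves finitely generated free modules over a group algebra. Hence $M$ is finitely presented over each copy of $\mathbb Q[G]$, and finitely generated over $\mathbb Q[C]$.

Choose finitely many $\mathbb Q[C]$-generators of $M$. Let $\widehat M$ be the $\mathbb Q[A]$-module with these generators, subject to finite sets of defining relations for $M$ over each of the three copies of $\mathbb Q[G]$. For each copy, the natural map $\widehat M\to M$ has an equivariant section fixing the generators. The three sections are $C$-equivariant, so they coincide. The common section is $A$-equivariant, hence onto. So $\widehat M\cong M$.

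A submodule of finite codimension contains $h(c)M$ for some nonzero polynomial $h$ over $\mathbb Q$. The element $c$ acts $\mathcal R$-linearly on $M$. Its eigenvalues are nonzero algebraic multiples of $\tau^{\pm2}$, so they are transcendental. Hence $\det h(c)\neq0$, and we take $J=(\det h(c))$. ∎

### The group $H_3$

Choose $\mathbb Q[A]$-generators $m_i=(Y_i,Y_i')$ of $M$, for $1\le i\le l$, such that all $Y_i$ and $Y_i'$ have nonzero determinant. To arrange this, include the pair of identity matrices and add suitable multiples of it to the other generators. Let $X=A\times\{1,\dots,l\}$.

For $Z\in M_N(\mathbb C)$, the formula
$$b\big((Y,Y'),(W,W')\big)=\operatorname{tr}\big(Z(Y'W+W'Y)\big)$$
defines an invariant symmetric form on $M$. Put
$$\kappa\big((a,i),(a',j)\big)=b(am_i,a'm_j)+b_{ij},$$
where $(b_{ij})$ is a symmetric matrix with $b_{ii}=-b(m_i,m_i)$. This kernel has finite rank, and
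$$\kappa\big((1,i),(a,i)\big)=\operatorname{tr}\big(ZY_i'(\Psi(a)+\Psi(a)^{-1}-2)Y_i\big).$$
By (6), a generic $Z$ makes this nonzero for all $i$ and all $a\neq1$. Generic off-diagonal entries $b_{ij}$ then make $\kappa$ a separating kernel.

Let $\mathcal N$ and $\widetilde M$ be the kernel and image of the map
$$\mathbb Q[X]\to M\oplus\mathbb Q^l,\qquad(a,i)\mapsto(am_i,\epsilon_i),$$
where $(\epsilon_i)$ is the standard basis. By Lemma 10, the kernel of $\mathbb Q[X]\to M$ is finitely generated, and $\mathcal N$ has finite codimension in it. Finite-dimensional $\mathbb Q[A]$-modules are finitely presented, so $\mathcal N$ is finitely generated too. Choose a finite generating set $R\subset\mathbb Z[X]$ of $\mathcal N$. Its elements are relations of $\kappa$. Let $H_3$ be given by Theorem B.

Let $\rho:H_3\to\mathrm{GL}_d(\overline{\mathbb Q})$. The group $A$ is finitely generated and $X$ has finitely many orbits, so all the $L_p$ have entries in one number field. Thus $p\mapsto L_p$ induces a $\mathbb Q[A]$-linear map $\mathcal L$ on $\widetilde M\cong\mathbb Q[X]/\mathcal N$, with finite-dimensional image over $\mathbb Q$.

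The module $\widetilde M$ has finite codimension in $M\oplus\mathbb Q^l$, because it surjects onto $M$. So $\ker\mathcal L\cap(M\oplus0)$ has finite codimension in $M$. By Lemma 10, it contains $JM$ for a nonzero ideal $J$.

By Lemma 9 there is $a\ne1$ with $\Theta(a)\equiv1\pmod J$. Then $am_1-m_1\in JM$, so $L_{(a,1)}=L_{(1,1)}$. Hence
$$\rho(x_{(a,1)}^m)=\rho(x_{(1,1)}^m),$$
and $\rho$ is not faithful.

## 8. Proof of Theorem A

Let $H=H_1*H_2*H_3$. It is torsion-free and hyperbolic. It is linear over $\mathbb C$ by Lemma 3, since the matrix entries of a faithful representation of a factor detect the trivial subgroup. Hence it is linear over $\mathbb R$.

The three non-embedding statements pass to $H$ from $H_1$, $H_2$ and $H_3$. A quasi-isometrically embedded representation, and in particular an Anosov representation, has discrete image and finite kernel. As $H$ is torsion-free, such a representation would be discrete and faithful. So none exists. ∎

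Our examples leave open whether every hyperbolic *discrete* subgroup of $\mathrm{GL}_n(\mathbb R)$ admits an Anosov representation.
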